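\documentclass{amsproc}
\usepackage{amsmath,amssymb}

\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\RN}{\mathrm N}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\CO}{\mathcal O}
\newcommand{\CK}{\mathcal K}
\newcommand{\CS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\eps}{\varepsilon}
\newcommand{\sumst}{\sideset{}{^*}\sum}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

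\title{Fourier Coefficients for $\GL_3$ along Binary Cubic Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain a power saving for sums of $\GL_3$ Fourier coefficients over the values of an irreducible binary cubic form. For the symmetric square of a non-CM holomorphic newform, and for every such cubic form, the smoothed sum over a box of side $X$ is $O(X^{7/4+\eps})$. This follows from the same bound for the coefficients of any cusp form on $\mathrm{PGL}_3$ over a cubic field, summed over the elements of trace zero.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Few arithmetic functions can be averaged with a power saving over the values of a sparse polynomial. For the divisor function, Greaves \cite{Gre} did this for irreducible binary cubic forms. Daniel \cite{Dan} found the leading term for quartic forms, and Leung and Pandey \cite{LP} recently saved a power for $x^4+y^4$ by passing to a quartic field. For cusp forms on $\GL_2$, quadratic polynomials were treated by Blomer \cite{Blo} and by Templier and Tsimerman \cite{TT}. For general polynomials there are logarithmic savings, due to Chiriac and Yang \cite{CY} and to Woo \cite{Woo}, who relates them to base change. These concern absolute values and do not detect cancellation.

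Less is known for $\GL_3$. Chanana and Singh \cite{CS1} and Sun and Yu \cite{SY} treat binary quadratic forms and sums of mixed powers by the circle method. Chatzakos and Sofos \cite{CS2} obtain cancellation for random polynomials. The basic estimate in this rank is Miller's bound \cite{Mil}
\begin{equation}\label{eq:Miller}
\sum_{n\leqslant N}\lambda_\pi(n)e(nz)\ll N^{3/4+\eps},
\end{equation}
where $e(z)=e^{2\pi iz}$. A binary cubic form takes only $O(N^{2/3})$ values up to $N$, so the right side of \eqref{eq:Miller} is larger than the number of terms. To our knowledge, no power saving has been available for a cusp form on $\GL_3$ along a given irreducible cubic form, such as $x^3+2y^3$. We prove one here.

\subsection{Statement of Results}

Let $F\in\BZ[x,y]$ be an irreducible cubic form, and let $K$ be the field generated by a root of $F(x,1)$. Let $\pi$ be a cuspidal automorphic representation of $\GL_3$ over $\BQ$ with trivial central character. Write $L(s,\pi)=\sum\lambda_\pi(n)n^{-s}$, and put $\lambda_\pi(-n)=\lambda_\pi(n)$ and $\lambda_\pi(0)=0$.

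By a \emph{cuspidal base change} of $\pi$ to $K$ we mean a cuspidal representation $\Pi$ of $\GL_3$ over $K$ whose Satake parameters at almost every prime, of norm $p^k$ say, are the $k$-th powers of those of $\pi_p$.

\begin{thm}\label{thm:Q}
Suppose that $\pi$ has a cuspidal base change to $K$. There is a positive integer $\Delta$, depending only on $\pi$ and $F$, such that for $W\in C_c^\infty(\BR^2)$, $X\geqslant1$ and $\eps>0$,
\[
\sum_{\substack{x,y\in\BZ\\ (F(x,y),\Delta)=1}}\lambda_\pi(F(x,y))\,W\Big(\frac xX,\frac yX\Big)\ll_{\pi,F,W,\eps}X^{7/4+\eps}.
\]
The coprimality condition may be omitted if $\pi_p$ is tempered for all $p\mid\Delta$.

The base change exists in each of the following cases.
\begin{itemize}
\item[(a)] $F$ is arbitrary and $\pi=\sym^2f$, where $f$ is a holomorphic or Maass newform with trivial nebentypus, not of dihedral, tetrahedral or octahedral type.
\item[(b)] $F$ has square discriminant and $\pi\not\cong\pi\otimes\chi$ for the cubic characters $\chi$ attached to $K$. This includes every $\pi$ of level one.
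\end{itemize}
\end{thm}

\begin{cor}\label{cor}
Let $f$ be a non-CM holomorphic newform of weight at least $2$, of any level and with trivial nebentypus. For every irreducible binary cubic form $F$,
\[
\sum_{x,y\in\BZ}\lambda_{\sym^2f}(F(x,y))\,W\Big(\frac xX,\frac yX\Big)\ll X^{7/4+\eps}.
\]
Moreover, there is $\eta>0$ such that
\[
\sum_{|x|,|y|\leqslant X}\lambda_{\sym^2f}(F(x,y))\ll X^{2-\eta}.
\]
\end{cor}

Both statements come from a theorem over the cubic field. Let $K$ be any cubic field, with ring of integers $\CO$. Let $\Pi$ be any cuspidal automorphic representation of $\GL_3$ over $K$ with trivial central character. Choose a positive integer $\Delta$ such that $K$ and $\Pi$ are unramified away from $\Delta$ and $\CO[1/\Delta]$ is a principal ideal domain. Let $S$ be the set of places dividing $\Delta\infty$, so that $\CO_S=\CO[1/\Delta]$. Let $A(\fn)$ be the coefficients of $L^S(s,\Pi)$, indexed by the ideals of $\CO_S$ and extended by zero to non-integral ideals.

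For archimedean $v$, let $w_v$ be a smooth function on $K_v$ supported in $1\leqslant|x|\leqslant4$. For $v\mid\Delta$, let $w_v$ be locally constant and supported in $\CO_v^\times$.

\begin{thm}\label{thm:K}
Let $X\geqslant1$. Let $0<t_v\leqslant X$ for $v\mid\infty$ and $0\neq t_v\in\CO_v$ for $v\mid\Delta$, and put $\phi(x)=\prod_{v\in S}w_v(x_v/t_v)$. Then, for every nonzero $\delta\in\CO_S$,
\[
\sum_{\substack{\alpha\in K^\times\\ \Tr\alpha=0}}A(\alpha/\delta)\,\phi(\alpha)\ll X^{7/4+\eps}.
\]
The implied constant depends only on $\Pi$, $\Delta$, $\eps$, the $w_v$ with $v\mid\Delta$, and bounds for the derivatives of the $w_v$ with $v\mid\infty$.
\end{thm}

\subsection{Remarks}

The sums above have $O(X^2)$ terms. Theorem \ref{thm:K} uses no bound for the coefficients beyond Rankin--Selberg theory. For the split form $xy(x+y)$, the model sum $\sum\lambda_\pi(x)\lambda_\pi(y)\lambda_\pi(x+y)$ is $O(X^{7/4+\eps})$ by \eqref{eq:Miller} and Parseval's identity. We reach the same exponent when the generating function does not factor. For a general $\pi$ and a non-normal $K$, the base change remains a hypothesis.

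We detect $\Tr\alpha=0$ with rational fractions $a/q$, $q\leqslant X^{1/2}$, and apply the Vorono\"i formula of Ichino and Templier \cite{IT} over $K$. For a single fraction this leads to $X^{9/4+\eps}$, which is Qi's extension \cite{Qi} of Miller's bound. We use his estimates for the archimedean Hankel transforms. Square-root cancellation in $a$ saves $X^{1/4}$ and only restores the trivial bound. The last factor $X^{1/4}$ comes from the sum over $q$. Since the equation is homogeneous, the sum over $a$ produces Ramanujan sums, and these are large only on the quadric cone $\RN(x)\Tr(1/x)=0$. Correlations between different moduli then reduce to a divisor bound and a count of points on that cone.

Gaining from both $a$ and $q$ is the double Kloosterman refinement; see \cite{HB1}. The use of Cauchy--Schwarz and Poisson summation after the $\GL_3$ Vorono\"i formula follows Munshi \cite{Mun}. A similar treatment of local factors whose Fourier coefficients are concentrated on a cone appears, for a different problem, in \cite[\S10.2]{Dav}.

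\section{Notation for the Cubic Field}

Until \S\ref{sec:Q} we work in the setting of Theorem \ref{thm:K}. An ideal is a nonzero fractional ideal of $\CO_S$, and $\RN\fa$ is its norm. An element of $K^\times$ also stands for the ideal it generates. In particular $\RN\delta=\prod_{v\in S}\|\delta\|_v$, where $\|\ \|_v$ is the normalized absolute value. From now on the field norm is written $\RN_{K/\BQ}$.

Let $\psi=\prod\psi_v$ be the standard character of $\mathbb A_K/K$, so that
\[
e(\Tr\alpha)=\prod_{v\nmid\infty}\psi_v(\alpha)=\prod_{v\mid\infty}\psi_v(-\alpha),\qquad\alpha\in K.
\]
We write $\psi_S$, $\psi^S$ and $\psi_p$ for the products over $v\in S$, $v\notin S$ and $v\mid p$. We give $K_S=\prod_{v\in S}K_v$ its self-dual measure and put $\widehat\Phi(\xi)=\int\Phi(x)\psi_S(-x\xi)\,dx$. An ideal $\fm$ is a lattice in $K_S$ with covolume $\RN\fm$ and dual $\fm^{-1}$.

For a tuple $M=(M_v)_{v\in S}$ of positive numbers, put $[M]=\prod M_v$. The group $K_S^\times$ is the disjoint union of the \emph{shells}
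\[
\Omega(M)=\{x: M_v<\|x\|_v\leqslant2M_v\text{ for }v\mid\infty,\ \ \|x\|_v=M_v\text{ for }v\mid\Delta\},
\]
where $M_v\in2^{\BZ}$ for $v\mid\infty$ and $M_v\in\|K_v^\times\|_v$ for $v\mid\Delta$.

Finally, let
\[
E(x)=\tfrac12\big((\Tr x)^2-\Tr x^2\big).
\]
In terms of the conjugates of $x$ this is $x_1x_2+x_2x_3+x_3x_1$. Thus $E$ is a nondegenerate ternary quadratic form, integral on $\CO$, and $E(x)=\RN_{K/\BQ}(x)\Tr(1/x)$ for $x\ne0$.

\section{The Vorono\"i Formula and Its Character Sums}

\subsection{The Formula of Ichino and Templier}

For $v\in S$ and $g\in C_c^\infty(K_v^\times)$, the Hankel transform $\widetilde g$ is determined by
\begin{equation}\label{eq:Hankel}
\int\widetilde g(y)\chi^{-1}(y)\|y\|_v^s\,d^\times y=\gamma(1-s,\Pi_v\otimes\chi,\psi_v)\int g(x)\chi(x)\|x\|_v^{1-s}\,d^\times x
\end{equation}
for unitary $\chi$ and large $\mathrm{Re}\,s$. The transform of $g(cx)$ is $\|c\|_v^{-1}\widetilde g(y/c)$. Product functions on $K_S^\times$ are transformed place by place.

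The Fourier coefficients of the contragredient of $\Pi$ are
\begin{equation}\label{eq:Hecke}
B(\fa,\fn)=\sum_{\fd\mid(\fa,\fn)}\mu(\fd)A(\fa/\fd)\overline{A(\fn/\fd)}
\end{equation}
for integral $\fa,\fn$, and zero otherwise. For an integral ideal $\fr$, and $\beta\in K$ lying in $\fr^{-2}$ locally at the primes dividing $\fr$, put
\[
\Kl(\beta;\fr)=\prod_{v\mid\fr}\sum_y\psi_v(y+\beta/y),
\]
where $y$ runs over the generators of the module $\fr_v^{-1}/\CO_v$.

\begin{prop}[{\cite[Theorem 1]{IT}}]\label{prop:Vor}
Let $g=\prod_{v\in S}g_v$ with $g_v\in C_c^\infty(K_v^\times)$. Let $\zeta\in K^\times$, and define $\fq$ by $\fq^{-1}=\CO_S+\zeta\CO_S$. Then
\[
\sum_{\gamma\in K^\times}A(\gamma)\psi^S(\zeta\gamma)g(\gamma)=\sum_{\fa\fr=\fq}\frac1{\RN(\fq\fr)}\sum_{\gamma\in K^\times}B(\fa,\gamma\fq\fr^2)\Kl(\pm\gamma/\zeta;\fr)\widetilde g(\gamma),
\]
where $\fa$ and $\fr$ are integral.
\end{prop}

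This is the cited theorem for the test functions $\|x\|_vg_v(x)$, with the local Kloosterman integrals written out as in \cite[\S3.1]{Qi}. The dual Whittaker function takes the value $B(\fa,\fn)/\RN(\fa\fn)$ at $\mathrm{diag}(\fa\fn,\fa,1)$. The sign $\pm$ is fixed, and it disappears when we sum over numerators.

\subsection{Summation over the Numerators}\label{sec:char}

Fix integral ideals $\fa$ and $\fe$ with $\fe\mid\delta$. Put
\[
\fb=\fa\fe,\qquad\fm=\fa^2\fe^3/\delta,
\]
and let $b$ be the least positive integer in $\fb$. Note that
\begin{equation}\label{eq:incl}
\fb/\fm=(\delta/\fe)\fb^{-1}\subset\fb^{-1}.
\end{equation}
Call a positive integer $u$ \emph{admissible} if $(u,\Delta)=1$, $b\mid u$ and $(u,\delta)=\fe$. For such $u$ and $m\in\fm$, define
\[
\CK_u(m)=\sumst_{a\bmod u}\Kl\Big(\frac m{au^2};\frac u\fb\Big).
\]
At a prime $v$ dividing $u/\fb$, the ideals $\fe$ and $\delta$ have the same valuation. Hence $\fm_v=\fb_v^2$, and the Kloosterman sums are defined.

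\begin{lem}\label{lem:char}
Let $u$ be admissible.

{\rm(1)} The function $\CK_u$ is periodic modulo $u\fm/\fb$, and the mean value of $|\CK_u|^2$ is at most $u^4b/\RN\fb$.

{\rm(2)} If $p\nmid u\Delta\RN\delta$ is prime, then $\CK_{up}=\CK_u\mathcal L_p$, where
\[
\mathcal L_p(m)=\sum_{x\in(\CO/p)^\times}c_p(\Tr\bar x)\,\psi_p(mx/p).
\]
Here $c_p$ is the Ramanujan sum and $\bar x$ is the inverse of $x$. We have
\[
|c_p(\Tr\bar x)|\leqslant(p,E(x)).
\]
\end{lem}

\begin{proof}
Put $\fr=u/\fb$ and $\psi_\fr=\prod_{v\mid\fr}\psi_v$. Replacing $y$ by $y/a$ gives
\begin{equation}\label{eq:expand}
\CK_u(m)=\sum_y\sigma(y)\,\psi_\fr\Big(\frac m{u^2y}\Big),\qquad\sigma(y)=\sumst_{a\bmod u}\psi_\fr(ay),
\end{equation}
where $y$ runs over the generators of $\fr^{-1}/\CO_S$. Locally at $\fr$ we have $\fm/u^2=\fr^{-2}$, and $1/y-1/y'\in\fr^2$ if and only if $y-y'$ is integral. So distinct $y$ give distinct characters of $\fm/\fm\fr$. The mean square is therefore at most
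\[
\sum_{y\in\fr^{-1}/\CO_S}|\sigma(y)|^2\leqslant\RN\fr\cdot\#\{a,a'\bmod u:a-a'\in\fr\}.
\]
If $a-a'\in\fr$, then $u\mid b(a-a')$, so there are at most $ub$ pairs. As $\RN\fr=u^3/\RN\fb$, this proves (1).

For (2), split the sum over $a$ by the Chinese remainder theorem. The units $p^2$ modulo $u$ and $u^2$ modulo $p$ are absorbed by the respective variables. The factor at $p$ is \eqref{eq:expand} with $y=\bar x/p$. Finally, $c_p(\Tr\bar x)$ equals $p-1$ if $p\mid E(x)$, and $-1$ otherwise.
\end{proof}

\section{Mean Square of the Fourier Coefficients}

Rankin--Selberg theory \cite{JS} gives
\begin{equation}\label{eq:RS}
\sum_{\RN\fn\leqslant Z}|A(\fn)|^2\ll Z.
\end{equation}
Put $A^*(\fa)=\sum_{\fd\mid\fa}|A(\fd)|$. By Cauchy--Schwarz and partial summation,
\begin{equation}\label{eq:Astar}
\sum_{\RN\fa\leqslant Z}\frac{A^*(\fa)}{\RN\fa}\ll Z^\eps.
\end{equation}

\begin{lem}\label{lem:RS}
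For any ideal $\fm$, integral ideal $\fa$ and shell $\Omega(M)$,
\[
\sum_{m\in\fm\cap\Omega(M)}|B(\fa,m/\fm)|^2\ll A^*(\fa)^2\frac{[M]}{\RN\fm}.
\]
\end{lem}

\begin{proof}
The ideals $m/\fm$ have norm $O([M]/\RN\fm)$. Two elements of $\Omega(M)$ that generate the same ideal differ by a unit of $\CO$ with bounded conjugates, so each ideal occurs $O(1)$ times. Now apply \eqref{eq:Hecke}, Minkowski's inequality and \eqref{eq:RS}.
\end{proof}

\section{Estimates for Hankel Transforms}

Fix $v\in S$ and drop it from the notation. We need the transform of
\[
g(x)=w(x/t)\psi(\rho x),
\]
with $w$ and $t$ as in Theorem \ref{thm:K}. Put $T=\|t\|$.

\begin{lem}\label{lem:arch}
Let $v$ be archimedean, let $y_0\geqslant1+|\rho t|$, and put $Y=\|y_0\|$. If $D$ is a monomial of degree $j\geqslant0$ in $y\,\partial/\partial y$ and, for complex $v$, in $\bar y\,\partial/\partial\bar y$, then
\[
D\widetilde g(y)\ll_jy_0^j\,(T/\|y\|)^{1/2}.
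\]
There is a constant $c$ such that $\widetilde g(y)\ll_NT\,(T\|y\|)^{-N}$ for all $N\geqslant1$ when $\|y\|>cY^3/T$.
\end{lem}

\begin{proof}
The case $j=0$ and the last assertion are \cite[Corollary 5.7]{Qi}. That result is stated for large $t$, and the scaling rule after \eqref{eq:Hankel} gives it for all $t$. By \eqref{eq:Hankel}, $y\,\partial\widetilde g/\partial y$ is the transform of $-g-x\,\partial g/\partial x$. The latter is $y_0$ times a function of the same shape as $g$, whose weight has bounded derivatives. The conjugate operator behaves in the same way, and we conclude by induction on $j$.
\end{proof}

\begin{lem}\label{lem:nonarch}
Let $v\mid\Delta$ and $Y=\max(1,\|\rho\|)$. Then $\widetilde g$ is invariant under $1+\fp^k$ for some $k\geqslant1$ with $\RN\fp^k\ll Y$. It is supported in $\|y\|\ll Y^3/T$, and $\int|\widetilde g(y)|^2dy\ll T$.
\end{lem}

\begin{proof}
The function $g$ is supported on $\|x\|=T\leqslant1$, so it is invariant under such a group $1+\fp^k$. Only characters of conductor exponent at most $k$ contribute to \eqref{eq:Hankel}, and the invariance of $\widetilde g$ follows.

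For these $\chi$, the conductor exponent of $\Pi_v\otimes\chi$ is at most $3k+O(1)$ by \cite{BH}. We have
\[
\gamma(1-s,\Pi_v\otimes\chi,\psi)=\epsilon(1-s,\Pi_v\otimes\chi,\psi)\frac{L(s,\widetilde\Pi_v\otimes\chi^{-1})}{L(1-s,\Pi_v\otimes\chi)}.
\]
Put $Z=\RN\fp^{s}$. The epsilon factor is a monomial in $Z$ of degree at most $3k+O(1)$. The numerator is a power series in $Z^{-1}$, and the inverse of the denominator is a polynomial in $Z$ of degree at most $3$. The integral on the right of \eqref{eq:Hankel} is a multiple of $T^{-s}$. Comparing powers of $Z$ gives the support.

Since $\Pi_v$ is unitary and generic, this gamma factor is holomorphic for $\mathrm{Re}\,s\geqslant1/2$ and has modulus one on $\mathrm{Re}\,s=1/2$. Plancherel's formula gives $\int|\widetilde g|^2=\int|g|^2\ll T$.
\end{proof}

\section{Proof of Theorem \ref{thm:K}}

Put $Q=X^{1/2}$, $T_v=\|t_v\|_v$, and
\[
\CS(z)=\sum_{\alpha\in K^\times}A(\alpha/\delta)\phi(\alpha)e(z\Tr\alpha),\qquad z\in\BR.
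\]
Only $\alpha\in\CO$ contribute. We may assume that some term is nonzero. Then $\RN\delta\ll[T]\ll X^3$, and each $T_v\gg X^{-3}$. We fix $\eps>0$ and write $\preccurlyeq$ for $\ll$ with an extra factor $X^{O(\eps)}$.

\begin{prop}\label{prop:key}
If $1/2\leqslant C\leqslant Q$ and $|z|\leqslant X^\eps/(CQ)$, then
\[
\sum_{C<q\leqslant2C}\ \Big|\sumst_{a\bmod q}\CS\Big(\frac aq+z\Big)\Big|\preccurlyeq CX^{9/4}.
\]
\end{prop}

To deduce the theorem, we use the delta symbol of Duke, Friedlander and Iwaniec \cite{DFI} in the form given by Marmon and Vishe \cite[Proposition 1.2]{MV}. There are functions $p_q(z)\ll1$ such that, for all $n\in\BZ$ and all $N$,
\[
1_{n=0}=\sum_{q\leqslant Q}\ \sumst_{a\bmod q}\int_{|z|<(qQ)^{-1+\eps}}p_q(z)\,e\Big(\Big(\frac aq+z\Big)n\Big)dz+O_{N,\eps}(Q^{-N}).
\]
Insert this with $n=\Tr\alpha$. By the proposition, each dyadic range of $q$ contributes $\preccurlyeq(CQ)^{-1}CX^{9/4}=X^{7/4}$, as required. The rest of this section proves the proposition.

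\subsection{Applying the Vorono\"i Formula}

Write $q=q_0q_1$ with $q_0\mid\Delta^\infty$ and $(q_1,\Delta)=1$, and write $a/q\equiv a_0/q_0+a_1/q_1\pmod1$. There are $O(X^\eps)$ values of $q_0$, and at most $q_0$ values of $a_0$ for each. Fix both, and put $C_1=C/q_0$. It is enough to prove
\begin{equation}\label{eq:goal}
\sum_{\substack{C_1<q_1\leqslant2C_1\\(q_1,\Delta)=1}}\epsilon_{q_1}\sumst_{a_1\bmod q_1}\CS\Big(\frac{a_0}{q_0}+\frac{a_1}{q_1}+z\Big)\preccurlyeq C_1X^{9/4}
\end{equation}
for arbitrary $|\epsilon_{q_1}|\leqslant1$.

Let $g_v(x)=w_v(x/t_v)\psi_v(\rho_vx)$, where $\rho_v=-z$ for $v\mid\infty$ and $\rho_v=a_0/q_0$ for $v\mid\Delta$. Lemmas \ref{lem:arch} and \ref{lem:nonarch} apply with $Y_v=\|2X^\eps Q/C\|_v$ and $Y_v=\|q_0\|_v^{-1}$ respectively. Put $H_v=\|X^\eps Q\|_v$ for $v\mid\infty$ and $H_v=1$ for $v\mid\Delta$. Then
\begin{equation}\label{eq:H}
\|q\|_vY_v\ll H_v,\qquad T_v\leqslant H_v^2,\qquad[H]\preccurlyeq X^{3/2}.
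\end{equation}

Apply Proposition \ref{prop:Vor} to the function $g(\delta x)$, with $\zeta=a_1\delta/q_1$ and $1\leqslant a_1\leqslant q_1$. Here $\fq=q_1/\fe$ with $\fe=(q_1,\delta)$. Substitute $\gamma=\delta m/q^3$ in the dual sum. In the notation of \S\ref{sec:char},
\[
\gamma\fq\fr^2=\frac m\fm,\qquad\frac\gamma\zeta=\frac m{a_1q_0^3q_1^2},\qquad\frac1{\RN\delta\,\RN(\fq\fr)}=\frac{\RN\fm}{q_1^6\,\RN\fb}.
\]
The factor $\pm q_0^3$ is absorbed by $a_1$. Hence the left side of \eqref{eq:goal} equals
\begin{equation}\label{eq:dual}
\sum_{\fe\mid\delta}\sum_\fa\frac{\RN\fm}{\RN\fb}\sum_{0\neq m\in\fm}B(\fa,m/\fm)\sum_{q_1}\frac{\epsilon_{q_1}}{q_1^6}\,\CK_{q_1}(m)\,\widetilde g\Big(\frac m{q^3}\Big),
\end{equation}
where $q_1\in(C_1,2C_1]$ is admissible. In particular $\RN\fb\ll Q^3$.

Split the sum over $m$ into shells. By Lemmas \ref{lem:arch} and \ref{lem:nonarch} and by \eqref{eq:H}, we may restrict to
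\begin{equation}\label{eq:M}
M_v\ll H_v^3/T_v\qquad(v\in S).
\end{equation}
The error is $O(X^{-N})$, because $Y_v\geqslant X^\eps$ for $v\mid\infty$. A shell that meets $\fm$ has $[M]\gg\RN\fm\gg X^{-3}$, so $O(X^\eps)$ shells remain.

Next write $q_1=q_2n$, where $n$ is the product of the primes $p\nmid b\,\RN\delta$ that divide $q_1$ exactly once. Then $q_2$ is admissible, and $q_2/b$ is a squarefull number times a divisor of $(b\,\RN\delta)^\infty$. Therefore
\begin{equation}\label{eq:q2}
\sum_{q_2}(b/q_2)^{1/2}\preccurlyeq1.
\end{equation}

Fix $\fa$, $\fe$, $q_2$ and $M$. Let $U=\prod U_v\geqslant0$ majorize the indicator function of $\Omega(M)$, where $U_v$ is a smooth dyadic bump for $v\mid\infty$ and the indicator function of $\|x\|_v=M_v$ for $v\mid\Delta$. By Cauchy--Schwarz and Lemma \ref{lem:RS}, the corresponding part of \eqref{eq:dual} is
\begin{equation}\label{eq:CS}
\ll\frac{A^*(\fa)}{C_1^6\,\RN\fb}\big([M]\,\RN\fm\cdot\Sigma\big)^{1/2},
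\end{equation}
where, with new coefficients $|\epsilon_n|\leqslant1$ and with $q=q_0q_2n$,
\[
\Sigma=\sum_{m\in\fm}U(m)\Big|\sum_n\epsilon_n\,\CK_{q_2n}(m)\,\widetilde g\Big(\frac m{q^3}\Big)\Big|^2.
\]

\subsection{Correlation of Two Moduli}

Open the square, and consider two moduli $q=q_0q_2n$ and $q'=q_0q_2n'$. Put $u=q_2(n,n')$, so that $q=q_0ur$ and $q'=q_0ur'$. The integer $rr'$ is squarefree and coprime to $u\Delta\RN\delta$, and
\[
r,r'\leqslant R:=2C_1/u.
\]
By Lemma \ref{lem:char}, we must estimate $\sum_{m\in\fm}\mathcal H(m)\Phi(m)$, where
\[
\mathcal H=|\CK_u|^2\prod_{p\mid r}\mathcal L_p\prod_{p\mid r'}\overline{\mathcal L_p},\qquad\Phi(x)=U(x)\,\widetilde g(x/q^3)\,\overline{\widetilde g(x/q'^3)}.
\]

The function $\mathcal H$ is periodic modulo $urr'\fm/\fb$. Since $q_0$ is a unit of $\CO_S$, it is a combination of the characters
\[
m\mapsto\psi^S\Big(\frac{m\nu}{qr'}\Big)=\psi_S\Big(-\frac{m\nu}{qr'}\Big),\qquad\nu\in\fb/\fm.
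\]
Let $\widehat{\mathcal H}(\nu)$ be the coefficient of this character. Poisson summation gives
\begin{equation}\label{eq:Poisson}
\sum_{m\in\fm}\mathcal H(m)\Phi(m)=\frac1{\RN\fm}\sum_{\nu\in\fb\fm^{-1}}\widehat{\mathcal H}(\nu)\,\widehat\Phi\Big(\frac\nu{qr'}\Big).
\end{equation}

By the Chinese remainder theorem, $\widehat{\mathcal H}(\nu)$ is a product of Fourier coefficients of the factors of $\mathcal H$. Each coefficient of $|\CK_u|^2$ is bounded by its mean value. At $p\mid rr'$, the relevant frequency $x$ is congruent to $\nu$ times a \emph{rational} unit, so $p\mid E(x)$ if and only if $p\mid E(\nu)$. Lemma \ref{lem:char} now yields
\begin{equation}\label{eq:Hhat}
|\widehat{\mathcal H}(\nu)|\leqslant\frac{u^4b}{\RN\fb}\,(r,E(\nu))\,(r',E(\nu)).
\end{equation}
The greatest common divisors make sense because $\nu$ is integral at the primes dividing $rr'$.

We claim that, for every $N$,
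\begin{equation}\label{eq:Phihat}
\widehat\Phi(\xi)\ll_NC_1^9\,[T]\prod_{v\in S}\Big(1+\frac{\|\xi\|_vM_v}{Y_v}\Big)^{-N}.
\end{equation}
For $v\mid\infty$, Lemma \ref{lem:arch} shows that $\Phi_v\ll\|q\|_v^3T_v/M_v$ on a set of measure $O(M_v)$. Each derivative costs a factor $(Y_v/M_v)^{1/[K_v:\BR]}$, and we integrate by parts. For $v\mid\Delta$, Lemma \ref{lem:nonarch} and Cauchy--Schwarz give $\int|\Phi_v|\ll\|q\|_v^3T_v$. Moreover, $\Phi_v$ is invariant under translation by a ball of radius $\gg M_v/Y_v$, so $\widehat\Phi_v$ is supported in $\|\xi\|_v\ll Y_v/M_v$. Since $\prod_{v\in S}\|q\|_v^3=q_1^9$, the claim follows.

Put $\Lambda_v=1+H_v/M_v$. By \eqref{eq:H} and \eqref{eq:Phihat}, the terms of \eqref{eq:Poisson} decay rapidly outside the box
\[
\|\nu\|_v\leqslant\Lambda_v\|R\|_v\quad(v\mid\infty),\qquad\|\nu\|_v\leqslant\Lambda_v\quad(v\mid\Delta).
\]
Also $\nu\in\fb^{-1}$ by \eqref{eq:incl}. We insert \eqref{eq:Hhat} and sum over $r$, $r'$ and $\nu$ by Lemma \ref{lem:cone}, applied to this box and its dyadic enlargements. This gives
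\[
\Sigma\preccurlyeq\frac{C_1^9[T]}{\RN\fm}\sum_{\substack{u\leqslant2C_1\\q_2\mid u}}\frac{u^4b}{\RN\fb}\Big(\frac{C_1}u\Big)^5[\Lambda]\,\RN\fb\preccurlyeq\frac{C_1^{14}[T][\Lambda]}{\RN\fm}\cdot\frac b{q_2}.
\]

\subsection{Conclusion}

By \eqref{eq:H} and \eqref{eq:M}, we have
\[
M_vT_v\Lambda_v=M_vT_v+T_vH_v\ll H_v^3.
\]
Thus $[M][T][\Lambda]\preccurlyeq X^{9/2}$, and \eqref{eq:CS} is
\[
\preccurlyeq C_1X^{9/4}\,\frac{A^*(\fa)}{\RN\fa\,\RN\fe}\Big(\frac b{q_2}\Big)^{1/2}.
\]
Sum over the shells, over $q_2$ by \eqref{eq:q2}, over $\fa$ by \eqref{eq:Astar}, and over $\fe\mid\delta$. We obtain \eqref{eq:goal}. This proves Proposition \ref{prop:key} and Theorem \ref{thm:K}.

\section{Proof of Theorem \ref{thm:Q} and Corollary \ref{cor}}\label{sec:Q}

Let $\theta$ be a root of $F(x,1)$, so that $K=\BQ(\theta)$. Let $\Pi$ be the base change of $\pi$; its central character is trivial. Choose $\omega\in K^\times$ with $\Tr\omega=\Tr\omega\theta=0$ and $\omega,\omega\theta\in\CO$. The map
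\[
(x,y)\mapsto\alpha=\omega(x-\theta y)
\]
identifies $\BZ^2$ with a lattice $L$ in the plane $V=\{\alpha\in K:\Tr\alpha=0\}$. We have $F(x,y)=\kappa\,\RN_{K/\BQ}(\alpha)$ for a fixed $\kappa\in\BQ^\times$.

Choose $\Delta$ as in Theorem \ref{thm:K}. Enlarge it so that $\kappa$ and $\omega$ are units of $\CO_S$, that $\CO_S=\BZ[1/\Delta][\theta]$, and that $\pi$ is unramified and matches $\Pi$ away from $\Delta$. We also include all primes below a sufficiently large constant. Then $V\cap\CO_S=L[1/\Delta]$.

\subsection{Primes Not Dividing $\Delta$}

Suppose that $p\nmid\Delta$, that $x,y$ are not both divisible by $p$, and that a prime $\fp\mid p$ divides $x-\theta y$. Then $p\nmid y$ and $\fp=(p,x-\theta y)$. So $\fp$ is unique and has degree one. Consequently, the $p$-part of the ideal generated by a nonzero $\alpha\in V\cap\CO_S$ has the form
\begin{equation}\label{eq:shape}
p^J\quad\text{or}\quad p^J\fp^k,\qquad\RN\fp=p.
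\end{equation}
For $J=0$ the functions $\lambda_\pi(\RN\fn)$ and $A(\fn)$ agree on these ideals. The next lemma corrects for $J>0$.

\begin{lem}\label{lem:conv}
There are numbers $h(\fd)$, and for each integral ideal $\fd$ with $h(\fd)\neq0$ a positive integer $d=d(\fd)$ dividing $\fd$ and coprime to $\Delta$, such that
\[
\lambda_\pi(\RN\alpha)=\sum_\fd h(\fd)A(\alpha/\fd)\qquad(0\neq\alpha\in V\cap\CO_S)
\]
and $\sum_\fd|h(\fd)|\,d(\fd)^{-7/4}<\infty$.
\end{lem}

\begin{proof}
We work at one prime $p$ and extend multiplicatively. Let $\mathcal D_0=\{(1)\}$. For $j\geqslant1$, let $\mathcal D_j$ consist of $p^j$, $p^j\fp$ and $p^j\fp^2$, where $\fp$ runs over the primes of degree one above $p$. We put $d=p^j$ on $\mathcal D_j$, and $h$ will be supported on these sets.

Let $\beta=\beta_p=3+6|\lambda_\pi(p)|$. The Satake parameters of $\pi_p$ are the roots of $Z^3-\lambda_\pi(p)Z^2+\overline{\lambda_\pi(p)}Z-1$, so they have modulus at most $\beta/3$. Hence $|\lambda_\pi(p^k)|\leqslant\beta^k$, and $|A(\fn)|\leqslant\beta^k$ when $\RN\fn=p^k$.

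For $i\geqslant-2$, let $s_i$ be the sequence $(\lambda_\pi(p^{k+i}))_{k\geqslant0}$, with negative powers of $p$ contributing zero. Then
\[
s_i=\lambda_\pi(p)s_{i-1}-\overline{\lambda_\pi(p)}s_{i-2}+s_{i-3}\qquad(i\geqslant1).
\]
So $s_i$ is a combination of $s_0,s_{-1},s_{-2}$ whose coefficients have $\ell^1$-norm at most $\beta^{\max(i,0)}$.

Set $h((1))=1$. Let $J\geqslant1$, and suppose that $h$ has been defined on $\mathcal D_j$ for $j<J$. Write $h_j=\sum_{\fd\in\mathcal D_j}|h(\fd)|$, and consider
\[
G(\fn)=\lambda_\pi(\RN\fn)-\sum_{j<J}\sum_{\fd\in\mathcal D_j}h(\fd)A(\fn/\fd).
\]
Take $\fn=p^J\fp^k$ and regard each term as a sequence in $k$. The first is $s_{3J}$. For $\fd\in\mathcal D_j$, the sequence $A(\fn/\fd)$ is $A(\fn')s_i$, where $-1\leqslant i\leqslant J-j$ and $\fn'$ is prime to $\fp$, of norm at most $p^{2(J-j)}$. Therefore this sequence of values of $G$ equals $c_0s_0+c_1s_{-1}+c_2s_{-2}$, with
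\[
|c_0|+|c_1|+|c_2|\leqslant\beta^{3J}+\sum_{j<J}h_j\beta^{3(J-j)}.
\]
Taking $k=0$ shows that $c_0=G(p^J)$, which does not depend on $\fp$. Define
\[
h(p^J)=G(p^J),\qquad h(p^J\fp)=c_1,\qquad h(p^J\fp^2)=c_2.
\]
If there is no prime of degree one, only the first definition is needed, and $G(p^J)$ satisfies the same bound. The required identity now holds for the ideals \eqref{eq:shape} with this $J$. Later steps do not disturb it, since no member of $\mathcal D_j$ with $j>J$ divides them.

There are at most three primes $\fp$, so induction gives $h_J\leqslant(6\beta^3)^J$. By the Rankin--Selberg bound for $\pi$, we have $\beta_p\ll p^{1/2}$ and
\[
\sum_p\beta_p^3p^{-7/4}\ll\sum_p\beta_p^2p^{-5/4}<\infty.
\]
As $\Delta$ contains the small primes, $6\beta_p^3p^{-7/4}\leqslant1/2$ for $p\nmid\Delta$. Hence $\prod_p\sum_Jh_Jp^{-7J/4}$ converges.
\end{proof}

\subsection{Places in $S$}

Let $L'=L+\BZ$. This is a subgroup of finite index in $\CO$ with $L'\cap V=L$. For $p\mid\Delta$ and invertible $\alpha\in K\otimes\BQ_p$, put $k=\mathrm{ord}_p(\kappa\,\RN_{K/\BQ}\,\alpha)$. Define $\varphi_p(\alpha)$ to be zero unless $\alpha\in L'\otimes\BZ_p$. On that lattice, let it be $1_{k=0}$ if the coprimality condition is imposed, and $\lambda_\pi(p^k)$ if it is omitted. In the second case $\pi_p$ is tempered, so in both cases $\varphi_p(\alpha)\ll(1+|k|)^2$.

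Choose $W_1\in C_c^\infty(K\otimes\BR)$ with $W_1(\omega(x-\theta y))=W(x,y)$. By Lemma \ref{lem:conv}, the sum in Theorem \ref{thm:Q} equals
\begin{equation}\label{eq:final}
\sum_\fd h(\fd)\sum_{0\neq\alpha\in V}A(\alpha/\fd)\,W_1(\alpha/X)\prod_{p\mid\Delta}\varphi_p(\alpha).
\end{equation}
Every contributing $\alpha$ is integral with conjugates $O(X)$. It therefore lies in one of $O(X^\eps)$ shells, on which $\varphi_p\ll X^\eps$. For the same reason, $d(\fd)\ll X$.

Each $\varphi_p$ is invariant under a fixed open subgroup of $\prod_{v\mid p}\CO_v^\times$, which we may take to be a product over $v$. On a shell it is thus a combination of $O(1)$ indicator functions of cosets. A Fourier series expansion writes $W_1$ as an absolutely convergent combination of product functions with fixed compact support and uniformly bounded derivatives of each order. We also apply a smooth dyadic partition at each archimedean place.

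In this way the weight in \eqref{eq:final} becomes a combination of functions $\phi$ as in Theorem \ref{thm:K}, with $t_v\ll X$ for $v\mid\infty$ and with coefficients of total mass $O(X^\eps)$. Write $\fd=d\delta\CO_S$ and replace $\alpha$ by $d\alpha$. This replaces each $t_v$ by $t_v/d$. Since Theorem \ref{thm:K} is uniform in $\delta$, the sum \eqref{eq:final} is
\[
\ll X^\eps\sum_\fd|h(\fd)|\Big(\frac X{d(\fd)}\Big)^{7/4}\ll X^{7/4+\eps}.
\]

\subsection{Existence of the Base Change}

In case (b) the field $K$ is cyclic, and the assertion is due to Arthur and Clozel \cite[Chapter 3, Theorem 4.2]{AC}. If $\pi$ has level one, then $\pi\not\cong\pi\otimes\chi$ because $\chi$ is ramified.

In case (a), $f$ has an automorphic base change to $K$, by cyclic base change or by \cite{JPSS}. Let $\Pi$ be its symmetric square \cite{GJ}. This is an isobaric representation with the required Satake parameters. Write $\zeta_K(s)=\zeta(s)L(s,\tau)$ with $\tau$ automorphic on $\GL_2$ over $\BQ$. Up to finitely many Euler factors,
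\[
L(s,\Pi\times\widetilde\Pi)=\zeta_K(s)\prod_{k=2,4}L(s,\sym^kf)\,L(s,\sym^kf\times\tau).
\]
Under our hypothesis on $f$, the representations $\sym^2f$ and $\sym^4f$ are cuspidal on $\GL_3$ and $\GL_5$ \cite{GJ,Kim,KS}. So the right side is holomorphic for $\mathrm{Re}\,s>1$ and has at most a simple pole at $s=1$. By \cite{JS}, $\Pi$ is cuspidal. This completes the proof of Theorem \ref{thm:Q}.

\subsection{Proof of the Corollary}

The form $f$ falls under case (a), and $\sym^2f$ is tempered at every prime. This gives the first estimate.

Now let $W$ range over the Fr\'echet space of smooth functions supported in $[-2,2]^2$. By the uniform boundedness principle, the smoothed sum is $O(\|W\|_{C^k}X^{15/8})$ for some $k\geqslant1$. Smooth the indicator function of $[-1,1]^2$ at scale $X^{-1/(16k)}$, and bound the terms near the boundary by Deligne's estimate. The unsmoothed sum is then $O(X^{31/16}+X^{2-1/(16k)+\eps})$, which proves the second estimate.

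\appendix

\section{A Divisor Sum on the Quadric Cone}

\begin{lem}\label{lem:cone}
Let $\fb$ be an integral ideal with least positive integer $b$. Let $R\geqslant1$, and let $\Lambda_v\geqslant1$ for $v\in S$. Let $\mathcal Z$ be the set of $\nu\in\fb^{-1}$ such that $\|\nu\|_v\leqslant\Lambda_v\|R\|_v$ for $v\mid\infty$ and $\|\nu\|_v\leqslant\Lambda_v$ for $v\mid\Delta$. Then
\[
\sum_{\nu\in\mathcal Z}\Big(\sum_{\substack{r\leqslant R\\(r,b\Delta)=1}}(r,E(\nu))\Big)^2\ll_{K,\Delta,\eps}\big(R^5[\Lambda]\,\RN\fb\big)^{1+\eps}.
\]
\end{lem}

\begin{proof}
An adelic box of volume $Z$ contains $O(1+Z)$ elements of $K$; see \cite[\S V.1]{Lan}. Hence $\#\mathcal Z\ll R^3[\Lambda]\,\RN\fb$.

For $p\mid\Delta$, let $p^{k_p}$ be the least power of $p$ that is at least $\max_{v\mid p}\Lambda_v$. Put $D=b\prod_{p\mid\Delta}p^{k_p}$. For $\nu\in\mathcal Z$, the element $D\nu$ lies in $\CO$, and its conjugates are $O(bR[\Lambda])$. Moreover $(r,E(\nu))=(r,E(D\nu))$ for the $r$ in question.

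If $E(\nu)\neq0$, the inner sum is at most $R$ times the number of divisors of $E(D\nu)$. These terms contribute an acceptable amount.

If $E(\nu)=0$, the inner sum is at most $R^2$. A fixed nondegenerate ternary quadratic form has $O(Z^{1+\eps})$ integral zeros of size at most $Z$; this follows, for instance, from \cite[Theorem 3]{HB2}. So these terms contribute $O(R^4(bR[\Lambda])^{1+\eps})$. Since $b\leqslant\RN\fb$, the lemma follows.
\end{proof}

\end{document}
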